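\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Loops of Rational Curves and the Hodge-$\mathcal D$-Conjecture for Hyperk\"ahler Varieties and Cubic Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the higher Chow cycles carried by self-intersecting rational curves on a hyperk\"ahler variety. We construct a degenerating family of such curves from two Lagrangian projective spaces in the Hilbert scheme of a K3 surface, and derive a limit formula for its regulator. Using this formula, we prove that for every projective hyperk\"ahler manifold $X$ of $K3^{[n]}$ type or generalized Kummer type, the real regulator $CH^2(X,1)\otimes\R\to H^{1,1}(X,\R)$ is surjective and the indecomposable part of $CH^2(X,1)$ has infinite rank. We also prove both statements for $CH^3(Y,1)$ of every smooth cubic fourfold $Y$. This settles Beilinson's Hodge-$\mathcal D$-conjecture for $K_1$ of cubic fourfolds.
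\end{abstract}

\section{Introduction}
Regulators compare the algebraic $K$-theory of a variety with its Hodge theory. For $K_0$, the comparison leads to the Hodge conjecture. For $K_1$, it leads to Beilinson's Hodge-$\mathcal D$-conjecture \cite{Bei}\cite{Jan}, according to which all real classes of type $(k,k)$, including the transcendental ones, come from subvarieties equipped with rational functions.

Let $Y$ be a smooth complex projective variety. An element of the higher Chow group $CH^{k+1}(Y,1)$ is represented by a finite sum $\xi=\sum(Z_i,f_i)$, where $Z_i$ is a subvariety of codimension $k$, $f_i$ is a rational function on $Z_i$, and $\sum \mathrm{div}(f_i)=0$. Its real regulator $r(\xi)\in H^{k,k}(Y,\R)$ is defined by
\begin{equation}\label{reg}
 \int_Y r(\xi)\wedge\omega=\sum_i\int_{Z_i}\log|f_i|\,\omega
\end{equation}
for closed real forms $\omega$ of complementary type. The conjecture asserts the surjectivity of
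\begin{equation}\label{HD}
 r:CH^{k+1}(Y,1)\otimes\R\longrightarrow H^{k,k}(Y,\R).
\end{equation}
Cycles with constant $f_i$ are called decomposable, and their regulators span only the algebraic classes. The difficulty is to produce elements of the quotient $CH^{k+1}_{\ind}(Y,1)$ by the decomposable cycles. Indeed (\ref{HD}) is not surjective for very general surfaces of large degree in $\PP^3$ \cite{MS}, although it is still expected to be so for varieties over $\overline\Q$.

Positive results have mostly come from degeneration, and so concern the general member of a family. Chen and Lewis \cite{CL} proved the conjecture for general K3 and abelian surfaces, by letting rational curves on a K3 surface break along a Noether-Lefschetz divisor; see also \cite{CDKL}. Collino \cite{Co2} found indecomposable cycles on very general cubic fourfolds, and Ma \cite{Ma} constructed such cycles on the varieties of lines of cyclic cubic fourfolds. A second method moves a single cycle by isogenies. It was used by Nori \cite{No} and Collino \cite{Co1} to prove infinite generation for generic abelian varieties of small dimension, and by Spiess \cite{Sp} for products of elliptic curves over local fields. Results on K3 surfaces do not reach a very general cubic fourfold, or a variety of $K3^{[n]}$ type with Picard number one. Their transcendental lattices have rank $22$, which is too large for a projective K3 surface.

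We prove that \emph{the map (\ref{HD}) is surjective and $CH^{k+1}_{\ind}(Y,1)$ has infinite rank} in the following cases, with no assumption on the Picard number or the field of definition:
\begin{itemize}
\item $Y$ is any projective hyperk\"ahler manifold of $K3^{[n]}$ type or of generalized Kummer type, and $k=1$;
\item $Y$ is any smooth cubic fourfold, and $k=2$.
\end{itemize}
For a cubic fourfold, (\ref{HD}) is trivially surjective for all other $k$. For hyperk\"ahler manifolds we do not treat the intermediate degrees, nor the two deformation types of O'Grady.

In section 2, we recall how correspondences act on regulators. In section 3, we construct a rigid loop of two lines in the Hilbert scheme of a K3 surface, deform it over a $20$-dimensional base, and compute the logarithmic growth of its regulator. In section 4, we carry these cycles to an arbitrary variety of $K3^{[n]}$ type by Markman's correspondences \cite{Mar} and prove surjectivity. In section 5, we prove infinite rank by finding cycles whose regulators tend to infinity while those of their Galois conjugates stay bounded. In section 6, we deduce the results for cubic fourfolds and for generalized Kummer type.

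\section{Regulators and Correspondences}
\subsection*{The Transcendental Part of the Regulator}
All Chow groups are taken with rational coefficients. Up to normalization, $r(\xi)$ is the class of $\xi$ in real Deligne cohomology \cite{Jan}. Hence for an algebraic correspondence $\Gamma$ we have
\begin{equation}\label{funct}
 r(\Gamma_*\xi)=[\Gamma]_*\,r(\xi).
\end{equation}
Correspondences preserve decomposable cycles, and $r(Z,a)=\log|a|\,[Z]$ for $a\in\C^*$. Let $T^{2k}(Y)$ be the quotient of $H^{2k}(Y,\Q)$ by the algebraic classes. Then $r$ induces a map
$$
 r_{\tr}:CH^{k+1}_{\ind}(Y,1)\longrightarrow T^{2k}(Y)\otimes\R ,
$$
and (\ref{HD}) is surjective if and only if the image of $r_{\tr}$ spans the real $(k,k)$-part of the target.

\subsection*{Loops on Hyperk\"ahler Manifolds}
Let $X$ be a hyperk\"ahler (that is, irreducible holomorphic symplectic) manifold of dimension $2n\geq4$. Let $q$ be the Beauville-Bogomolov form on $H^2(X,\Z)$. It is primitive and satisfies the Fujiki relation $\int\alpha^{2n}=c_X\,q(\alpha)^n$. We refer to \cite{Bea}\cite{Huy} for the local Torelli theorem, the surjectivity of the period map, and the fact that $X$ is projective if it has an integral $(1,1)$-class of positive square. We identify $H^{4n-2}(X,\Q)=H_2(X,\Q)$ with $H^2(X,\Q)$ by the rule $q(c,\alpha)=\int_c\alpha$. For projective $X$, we identify $T^2(X)$ with the irreducible Hodge structure $T(X)=NS(X)^\perp$.

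By a \emph{loop} on $X$ we mean a nonconstant map $u:\PP^1\to X$ with $u(0)=u(\infty)$. When $X$ is projective, pushing forward the coordinate $z$ gives a cycle $\xi(u)\in CH^{2n}(X,1)$. We write $r(u)\in H^{1,1}(X,\R)$ for its regulator, so that
\begin{equation}\label{loopreg}
 q(r(u),[\omega])=\int_{\PP^1}\log|z|\,u^*\omega
\end{equation}
for every closed real $(1,1)$-form $\omega$.

\subsection*{Isogenies}
We need two theorems on projective manifolds of $K3^{[n]}$ type. Markman \cite{Mar} proved that every Hodge isometry between the groups $H^2(-,\Q)$ of two such manifolds of the same dimension is induced by an algebraic correspondence. Charles and Markman \cite{CM} proved that for an ample class $h$, the inverse of $h^{2n-2}:H^2\to H^{4n-2}$ is induced by an algebraic correspondence.

\begin{lem}\label{isogeny}
Let $X,X'$ be projective of $K3^{[n]}$ type, and let $f:H^2(X',\Q)\to H^2(X,\Q)$ be a Hodge isometry. There is $\Gamma\in CH^2(X'\times X)$ which induces $f$ on $H^{4n-2}(X',\Q)=H^2(X',\Q)$. In particular, for a loop $u$ on $X'$, the cycle $\Gamma_*\xi(u)\in CH^2(X,1)$ has regulator $f(r(u))$.
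\end{lem}
\begin{proof}
The transpose of a correspondence inducing $f^{-1}$ induces $f:H_2(X',\Q)\to H_2(X,\Q)$. It remains to show that our identification $H^{4n-2}(X,\Q)\to H^2(X,\Q)$ is algebraic. Let $h$ be ample on $X$. By the Fujiki relation there is $c\in\Q^*$ with $\int\alpha\alpha'h^{2n-2}=c\,q(\alpha,\alpha')$ whenever $\alpha\perp h$. So the identification agrees on $h^\perp$ with $c$ times the inverse of $h^{2n-2}$. Both maps preserve $\Q h$, so their difference is a multiple of the algebraic correspondence $h\times h$. The last assertion follows from (\ref{funct}).
\end{proof}

\section{A Degenerating Family of Loops}
Throughout this section we fix integers $n\geq2$ and $d\geq1$, and put $m=d+n+1$.

\subsection*{Two Lagrangian Projective Spaces}
We start from a configuration used by Mori and Mukai \cite{MM}. Let $\varphi:E\to E'$ be an isogeny of elliptic curves of degree $2m+1$, and let $S$ be the Kummer surface of $E\times E'$. The curve $E\times 0$ and the graph of $\varphi$ meet transversally in $2m+1$ points, of which only the origin is $2$-torsion. They therefore give smooth rational curves $C,C'\subset S$ meeting transversally in exactly $m$ points.

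Let $X_0=S^{[n]}$, with symplectic form $\Omega$, and put
$$
 \Lambda=H^2(X_0,\Z)=H^2(S,\Z)\oplus\Z\delta,\qquad q(\delta)=2-2n,
$$
where $2\delta$ is the divisor of nonreduced subschemes. The subvarieties
$$
 \Pi=C^{[n]},\qquad \Pi'=C'^{[n]}
$$
are Lagrangian copies of $\PP^n$. Choose distinct points $a_1,\dots,a_n,b\in C\cap C'$, and let
$$
 P=a_1+a_2+\cdots+a_n,\qquad Q=b+a_2+\cdots+a_n .
$$
The tangent space of $X_0$ at a reduced subscheme is the sum of the tangent spaces of $S$ at its points. Hence $\Pi$ and $\Pi'$ meet transversally at $P$ and at $Q$.

Let $\ell\subset\Pi$ and $\ell'\subset\Pi'$ be the lines joining $P$ to $Q$. They are obtained by fixing $a_2,\dots,a_n$ and moving the first point along $C$, respectively $C'$. Their tangent lines at $P$ are $T_{a_1}C$ and $T_{a_1}C'$, so
\begin{equation}\label{nonisotropic}
 \Omega(T_P\ell,T_P\ell')\neq0 .
\end{equation}
The discriminant of binary forms of degree $n$ has degree $2n-2$, which gives $\delta\cdot\ell=n-1$. Thus $[\ell]=C-\delta/2$ and $[\ell']=C'-\delta/2$. Define
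$$
 \beta=[\ell]+[\ell']=C+C'-\delta,\qquad \lambda=[\ell]-[\ell']=C-C' .
$$
Then
$$
 q(\beta)=2d,\qquad q(\beta,\lambda)=0,\qquad q(\lambda)=-2m-4 .
$$
The exceptional curve of $S$ over a point of order $2$ of $E\times0$ meets $C$ once and misses $C'$. Hence
\begin{equation}\label{div1}
 q(\beta,\Lambda)=\Z .
\end{equation}

\subsection*{Deformation of the Loop}
The space $V=\beta^\perp\subset\Lambda_\Q$ has signature $(2,20)$. Its period domain
$$
 \mathbb D=\{[v]\in\PP(V_\C):\ q(v)=0,\ q(v,\bar v)>0\}
$$
has two components. For $s\in\mathbb D$, let $V^{1,1}_s\subset V_\R$ be the negative definite $20$-dimensional space orthogonal to $s$. Let $\mathcal X\to B$ be the Kuranishi family of $X_0$, with $\dim B=21$, and let $D\subset B$ be the locus where $\beta$ has type $(1,1)$. By local Torelli, we may regard $D$ as a small ball in $\mathbb D$. The dimension count below follows \cite{Ran}\cite{CMP}.

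\begin{prop}\label{family}
After shrinking $D$, there exist a holomorphic function $t$ on $D$ and a holomorphic family of maps of class $\beta$,
$$
 u_s:\ \Sigma_s=\{(z,w)\in\PP^1\times\PP^1:\ zw=t(s)\}\longrightarrow X_s ,
$$
with $u_s(\infty,0)=u_s(0,\infty)$. The zero set of $t$ is $D\cap\lambda^\perp$. Over this set, the component $\{z=0\}$ has class $(\beta-\lambda)/2$.
\end{prop}
\begin{proof}
Let $\Sigma_0$ be obtained by joining $\ell$ and $\ell'$ at $P$ only, and mark its two points over $Q$. The natural map $u_0:\Sigma_0\to X_0$ is an unramified stable map of genus zero without automorphisms. Regard it as a map to the manifold $\mathcal X$, which has dimension $2n+21$ and whose first Chern class vanishes on the fibers. Its local moduli space has dimension at least $(2n+21)-3+2$. Each nearby map has image in a fiber. Asking that the two marked points have the same image therefore imposes $2n$ equations. We obtain a germ $L$ with $\dim L\geq20$, and a map $L\to B$ whose image lies in $D$.

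We claim that the fiber of $L\to B$ over $0$ has zero tangent space. A tangent vector gives a section of the normal bundle of $u_0$ in $X_0$. Its restriction to $\ell$ is a section $\nu$ of $N_{\ell/X_0}$ with at most a simple pole at $P$, in the direction $T_P\ell'$. The node is smoothed to first order exactly when this pole is present \cite[Lemma 2.6]{GHSt}. Now $\Omega(\nu,\cdot)|_\ell$ is a meromorphic $1$-form on $\ell$, regular outside $P$. Its residue at $P$ must vanish, so by (\ref{nonisotropic}) $\nu$ has no pole.

The deformation of the marked curve $\Sigma_0$ is thus trivial. The tangent vector is then given by sections $v$ and $v'$ of $T_{X_0}$ over $\ell$ and $\ell'$, which agree at $P$ and at $Q$. Since $\Pi$ is Lagrangian,
$$
 N_{\Pi/X_0}|_\ell\cong\Omega^1_\Pi|_\ell\cong\mathcal O(-2)\oplus\mathcal O(-1)^{n-1}.
$$
This bundle has no sections, so $v$ is tangent to $\Pi$. Likewise $v'$ is tangent to $\Pi'$. By transversality, both vanish at $P$ and $Q$. As $N_{\ell/\Pi}=\mathcal O(1)^{n-1}$, it follows that $v$ is tangent to $\ell$, and likewise $v'$ to $\ell'$. So the pair is an infinitesimal automorphism of the marked curve, which proves the claim.

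It follows that $L\to B$ is an embedding. Since $D$ is smooth of dimension $20$, we get $L_{\mathrm{red}}=D$. The versal deformation of the marked curve $\Sigma_0$ is $\{zw=t\}$, with marked points $(\infty,0)$ and $(0,\infty)$. This gives the function $t$ and the maps $u_s$, where we take $\ell'=\{z=0\}$. On the zero set of $t$ the two components have classes $[\ell]$ and $[\ell']$, so $\lambda$ has type $(1,1)$ there. This zero set contains $0$ and lies in the smooth connected hypersurface $D\cap\lambda^\perp$, so the two are equal.
\end{proof}

If $X_s$ has Picard number one, it is projective, and $\beta$ is ample because it has positive degree on $u_s$. Ampleness is an open condition, so
$$
 D^\circ=\{s\in D:\ t(s)\neq0,\ \beta\text{ is ample on }X_s\}
$$
is open and dense in $D$. For $s\in D^\circ$, the coordinate $z$ identifies $\Sigma_s$ with $\PP^1$ and makes $u_s$ a loop.

\subsection*{Growth of the Regulator}
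Let $s\in D^\circ$ tend to a point $s_0\in D\cap\lambda^\perp$. Extend a class in $H^{1,1}(X_{s_0},\R)$ to a continuous family of real $(1,1)$-classes. Let $\omega_s$ be their harmonic representatives for a smooth family of K\"ahler metrics. Let $\mu_z,\mu_w$ be the Fubini-Study area forms of the two factors of $\PP^1\times\PP^1$. Locally the family $u_s$ extends to a holomorphic map on $\PP^1\times\PP^1\times D$. Hence $|u_s^*\omega_s|\leq c\,(\mu_z+\mu_w)$ with $c$ independent of $s$.

Cut $\Sigma_s$ into the pieces $\Sigma_s^+=\{|z|\geq|w|\}$ and $\Sigma_s^-=\{|w|\geq|z|\}$. For $|t|\leq1$ we have $\mu_w\leq4\mu_z$ on $\Sigma_s^+$ and $\mu_z\leq4\mu_w$ on $\Sigma_s^-$. Substituting $z=t/w$ on the second piece gives
$$
 \int_{\Sigma_s}\log|z|\,u_s^*\omega_s
 =\int_{\Sigma_s^+}\log|z|\,u_s^*\omega_s-\int_{\Sigma_s^-}\log|w|\,u_s^*\omega_s+\log|t(s)|\int_{\Sigma_s^-}u_s^*\omega_s .
$$
The first two terms are bounded, because $\log|z|$ is integrable for $\mu_z$. By dominated convergence, the last integral tends to the integral of $u_{s_0}^*\omega_{s_0}$ over $\{z=0\}$. Applying this to a basis of $H^{1,1}(X_{s_0},\R)$ and using (\ref{loopreg}), we obtain

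\begin{prop}[Limit Formula]\label{limit}
As $s\in D^\circ$ tends to a point of $D\cap\lambda^\perp$,
$$
 \frac{r(u_s)}{\log|t(s)|}\longrightarrow\frac{\beta-\lambda}{2}\qquad\text{in }\Lambda_\R .
$$
\end{prop}

\section{Surjectivity of the Real Regulator}
Let $X$ be any projective manifold of $K3^{[n]}$ type, and let $h$ be an ample class. We apply section 3 with $2d=q(h)$. By Witt's theorem there is an isometry $H^2(X,\Q)\cong\Lambda_\Q$ taking $h$ to $\beta$. We call it a \emph{rational marking}, and use it to identify the two spaces. The period of $X$ is then a point $x\in\mathbb D$.

Let $G=SO(V)$, acting on $\Lambda_\Q$ and fixing $\beta$. Suppose that $g\in G(\Q)$ and $gx\in D^\circ$. Then
$$
 g^{-1}:H^2(X_{gx},\Q)\longrightarrow H^2(X,\Q)
$$
is a Hodge isometry. Let $\Gamma_g$ be a correspondence given by Lemma \ref{isogeny}, and put
$$
 \eta_g=\Gamma_{g*}\,\xi(u_{gx})\in CH^2(X,1),\qquad\text{so that}\quad r(\eta_g)=g^{-1}r(u_{gx}).
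$$
If a sequence of such elements $g_j$ converges to $g_\infty\in G(\R)$ with $g_\infty x\in D\cap\lambda^\perp$, the limit formula gives
\begin{equation}\label{moved}
 \frac{r(\eta_{g_j})}{\log|t(g_jx)|}\longrightarrow\frac{\beta-g_\infty^{-1}\lambda}{2}.
\end{equation}

Now take any $v\in V_x^{1,1}$ with $q(v)=q(\lambda)$. By Witt's theorem over $\R$, there is $g_\infty\in G(\R)$ that takes $x$ to the center of $D$ and $v$ to $\lambda$. The group $G(\Q)$ is dense in $G(\R)$, the map $g\mapsto gx$ is open, and $D^\circ$ is open and dense in $D$. So $g_\infty$ is the limit of a sequence $g_j$ as above. By (\ref{moved}), $\beta-v$ lies in the real span of the regulators, since this span is closed. The class $\beta$ comes from a decomposable cycle, and the vectors $v$ span $V_x^{1,1}$. We have proved

\begin{thm}[Surjectivity]\label{surj}
For every projective manifold $X$ of $K3^{[n]}$ type, the real regulator $CH^2(X,1)\otimes\R\to H^{1,1}(X,\R)$ is surjective.
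\end{thm}

\section{Conjugate Cycles and Infinite Rank}
We keep the notation of section 4. For the applications we prove infinite rank in a slightly stronger form.

\begin{thm}[Infinite Rank]\label{rank}
Let $X$ be a projective manifold of $K3^{[n]}$ type. Let $\Theta\in CH^{2n}(X\times X)$ induce an automorphism of $T(X)$. Then $\Theta_*CH^2_{\ind}(X,1)$ is infinite dimensional. In particular, $CH^2_{\ind}(X,1)$ has infinite rank.
\end{thm}

The proof occupies this section. The Picard number of $X$ is at most $21$. The value $21$ needs a separate argument, since $r_{\tr}$ vanishes in that case.

\subsection*{A Bound for Loops That Cannot Break}
Let $\mathcal M$ be the coarse moduli space of polarized hyperk\"ahler manifolds $(Y,h_Y)$ of dimension $2n$ which have the Fujiki constant of $X_0$ and satisfy $(H^2(Y,\Z),h_Y)\cong(\Lambda,\beta)$. It is quasi-projective of pure dimension $20$, and the period map
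$$
 \mathcal M\longrightarrow\mathcal S=O(\Lambda,\beta)\backslash\mathbb D
$$
is an algebraic morphism with finite fibers \cite[\S1]{GHS}.

The pairs which contain a curve of degree less than $2d$ form a constructible subset of $\mathcal M$. If $Y$ has Picard number one, then by (\ref{div1}) every curve class is an integral multiple of $h_Y$ and has degree at least $2d$. So this subset is nowhere dense. We may therefore choose a dense Zariski open set $\mathcal U\subset\mathcal S$ over which the period map is finite, and over which no $Y$ contains a curve of degree less than $2d$.

For a loop $u$ of class $h_Y$ on $Y$, let $R(u)$ be the component of $r(u)$ orthogonal to $h_Y$. We measure it by the norm $\|R\|^2=-q(R)$.

\begin{lem}\label{bound}
Let $\mathcal K\subset\mathcal U$ be compact. Then $\|R(u)\|$ is bounded as $u$ runs over all loops of class $h_Y$ on all $(Y,h_Y)\in\mathcal M$ with period in $\mathcal K$.
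\end{lem}
\begin{proof}
Take a sequence of such loops $u_j$ on varieties $Y_j$. It suffices to find a subsequence on which $\|R(u_j)\|$ is bounded. The period map is proper over $\mathcal U$. So we may assume that the $Y_j$ are fibers of the local polarized deformation of some $Y$ with period in $\mathcal K$, and that they tend to $Y$.

By properness of the space of stable maps, we may also assume that the unmarked maps $u_j$ converge to a genus zero stable map to $Y$ of degree $2d$. Each nonconstant component has degree at least $2d$, so there is only one. Stability then forces the domain to be $\PP^1$. Hence there are $\theta_j\in PGL_2(\C)$ such that the maps $u_j\theta_j$ converge uniformly, together with their derivatives.

Let $\omega_j$ be a convergent sequence of closed real $(1,1)$-forms on the $Y_j$ whose classes are orthogonal to the polarization. Then $\int u_j^*\omega_j=0$, so adding a constant to $\log|z|$ does not change (\ref{loopreg}). Writing $\chi$ for the chordal distance on $\PP^1$, we get
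$$
 q(R(u_j),[\omega_j])=\int_{\PP^1}\log\frac{\chi(z,\theta_j^{-1}(0))}{\chi(z,\theta_j^{-1}(\infty))}\ (u_j\theta_j)^*\omega_j .
$$
The forms $(u_j\theta_j)^*\omega_j$ are uniformly bounded, and $\int|\log\chi(z,a)|\,\mu_z$ is finite and independent of $a$. So the right side is bounded. Applying this to a convergent sequence of bases proves the lemma.
\end{proof}

Let $\mu\in\Lambda\cap V$ be primitive with $q(\mu)<0$. Each component of $\mathbb D\cap\mu^\perp$ maps onto an algebraic divisor of $\mathcal S$. At a very general point of this divisor the integral $(1,1)$-classes in $V$ are the multiples of $\mu$, so the divisor determines $q(\mu)$. Only finitely many divisors lie in $\mathcal S\setminus\mathcal U$. We can therefore fix an integer $e\geq0$ such that
\begin{equation}\label{large}
 |q(\mu)|>4^e\ \Longrightarrow\ \text{the points over $\mathcal U$ are dense in }\mathbb D\cap\mu^\perp .
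\end{equation}

\subsection*{Conjugation by an Automorphism of $\C$}
Let $\tau\in\mathrm{Aut}(\C)$, and let $Y$ be a projective hyperk\"ahler manifold. The conjugate $Y^\tau$ has a symplectic form, has $h^{2,0}=1$, and has no nontrivial connected finite \'etale cover. By the decomposition theorem \cite{Bea} it is hyperk\"ahler. Through \'etale cohomology with coefficients $\widehat\Z(1)$, we get an isomorphism
$$
 \tau_*:H^2(Y,\Z)\otimes\widehat\Z\longrightarrow H^2(Y^\tau,\Z)\otimes\widehat\Z ,
$$
compatible with cycle classes and intersection numbers. By the Fujiki relation, $\tau_*$ multiplies $q$ by a constant. This constant is a positive rational number, as one sees on an ample class. It is a unit at every prime, because both forms are primitive. Hence $\tau_*$ is an isometry, and the Fujiki constants agree.

Let $K\subset\C$ be a finitely generated field over which $(X,h)$ is defined. For $\tau\in\mathrm{Aut}(\C/K)$ we have $X^\tau=X$. Given a rational marking, $\tau_*$ becomes an adelic isometry $\rho(\tau)=(\rho_p(\tau))_p$ of $\Lambda_\Q$ fixing $\beta$, with $\rho_p(\tau)\in O(V\otimes\Q_p)$. We write $\Lambda_p=\Lambda\otimes\Z_p$.

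\begin{lem}\label{choice}
There exist $\tau\in\mathrm{Aut}(\C/K)$ and a rational marking such that $x$ lies in the component of $\mathbb D$ containing $D$, and
$$
 \rho_3(\tau)=1,\qquad 2^e\lambda\notin\rho_2(\tau)\Lambda_2 .
$$
\end{lem}
\begin{proof}
Embed $K$ in a finite extension of $\Q_2$. By the Hodge-Tate decomposition \cite{Fa}, $\rho_2$ has a nonzero Hodge-Tate weight, so its image is infinite. The group $\mathrm{im}(\rho_2)/\rho_2(\ker\rho_3)$ is a quotient of both a virtually pro-$2$ group and a virtually pro-$3$ group, so it is finite. Hence we can choose $\tau$ with $\rho_3(\tau)=1$ such that $M=\rho_2(\tau)^{-1}$ is not $\pm1$ on $V\otimes\Q_2$.

We claim that the vectors $gMg^{-1}\lambda$, for $g\in G(\Q_2)$, are unbounded. The $\Q_2$-points of the irreducible quadric $q(v)=q(\lambda)$ are Zariski dense in it, so they do not all lie in $\ker(M-1)\cup\ker(M+1)$. Choose such a point $v$ outside this union, and choose $g_0\in G(\Q_2)$ with $g_0v=\lambda$. Then
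$$
 g_0Mg_0^{-1}\lambda=c\lambda+v',\qquad 0\neq v'\perp\lambda .
$$
Replacing $g_0$ by $g_1g_0$, where $g_1$ fixes $\lambda$, replaces $v'$ by $g_1v'$. The complement of $\lambda$ in $V\otimes\Q_2$ has dimension $21$, so it is isotropic. By Witt's theorem the orbit of $v'$ consists of all its nonzero vectors of square $q(v')$, and this set is unbounded. The claim follows.

Changing the rational marking by $g\in G(\Q)$ replaces $x$ by $gx$ and $M$ by $gMg^{-1}$. The condition $gMg^{-1}\lambda\notin2^{-e}\Lambda_2$ defines a nonempty open subset of $G(\Q_2)$. The condition on $gx$ defines a nonempty open subset of $G(\R)$. By weak approximation \cite[Ch.~7]{PR}, some $g\in G(\Q)$ satisfies both.
\end{proof}

\subsection*{Proof of Theorem \ref{rank} for Picard Number at Most $20$}
Suppose that $\Theta_*CH^2_{\ind}(X,1)$ is finite dimensional. Enlarge $K$ so that $\Theta$, and finitely many cycles spanning this space, are defined over $K$. For $\tau\in\mathrm{Aut}(\C/K)$ and $\eta\in CH^2(X,1)$, the cycle $\Theta_*(\eta^\tau-\eta)$ is then decomposable. Since $\Theta$ is invertible on $T(X)$,
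\begin{equation}\label{invariant}
 r_{\tr}(\eta^\tau)=r_{\tr}(\eta).
\end{equation}

Choose $\tau$ and the rational marking as in Lemma \ref{choice}. Let $\Lambda'\subset\Lambda_\Q$ be the lattice with $\Lambda'_p=\rho_p(\tau)\Lambda_p$ for all $p$. It lies in the genus of $\Lambda$, contains $\beta$, and satisfies $q(\beta,\Lambda')=\Z$. The lattice $\Lambda$ is unique in its genus \cite{Ni}. By Eichler's criterion \cite{GHS}, its vectors of square $2d$ satisfying (\ref{div1}) form one $O(\Lambda)$-orbit. So there is $\gamma\in O(\Lambda_\Q)$ with
$$
 \gamma\Lambda'=\Lambda,\qquad\gamma\beta=\beta .
$$
Let $c\lambda$ generate $\Lambda'\cap\Q\lambda$. By Lemma \ref{choice}, the $2$-adic valuation of $c$ exceeds $e$. So $\mu=\gamma(c\lambda)$ is a primitive vector of $\Lambda\cap V$ whose square is a nonzero integer divisible by $4^{e+1}$. By (\ref{large}), we can choose
$$
 s_0\in D\cap\lambda^\perp\quad\text{such that $\gamma s_0$ lies over }\mathcal U .
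$$

Let $\Delta\subset G(\Q)$ be the group of elements preserving both $\Lambda_p$ and $\Lambda'_p$ for all $p\neq3$. The form on $V\otimes\Q_3$ is isotropic. By strong approximation for $\mathrm{Spin}(V)$ \cite[Ch.~7]{PR}, the closure of $\Delta$ in $G(\R)$ contains the identity component $G(\R)^+$. For $g\in\Delta$ we have
\begin{equation}\label{lattices}
 \rho_p(\tau)\,g^{-1}\Lambda_p=g^{-1}\Lambda'_p\qquad\text{for all }p .
\end{equation}
Indeed, both sides equal $\Lambda'_p$ if $p\neq3$, and both equal $g^{-1}\Lambda_3$ if $p=3$.

Let $g\in\Delta$ with $gx\in D^\circ$. The conjugate correspondence $\Gamma_g^\tau$ induces a morphism of Hodge structures
$$
 f_g:H^2(X_{gx}^\tau,\Q)\longrightarrow H^2(X,\Q),\qquad f_g\circ\tau_*=\rho(\tau)\circ g^{-1}.
$$
Thus $f_g$ is an isometry which takes the polarization to $\beta$. By (\ref{lattices}) it takes the integral cohomology onto $g^{-1}\Lambda'$. So $\gamma gf_g$ identifies $H^2(X_{gx}^\tau,\Z)$ with $\Lambda$, and \emph{the conjugate variety $X_{gx}^\tau$ is a point of $\mathcal M$ with period $\gamma gx$.} Moreover $r(\eta_g^\tau)=f_g(r(u_{gx}^\tau))$, and $r_{\tr}(\eta_g^\tau)$ is the orthogonal projection of this class to $T(X)_\R$. Hence
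\begin{equation}\label{compare}
 \|r_{\tr}(\eta_g^\tau)\|\leq\|R(u_{gx}^\tau)\| .
\end{equation}

Since the Picard number is at most $20$, there is a vector $v\in T(X)_\R\cap V_x^{1,1}$ with $q(v)=q(\lambda)$. The points $x$ and $s_0$ lie in the same component of $\mathbb D$, so there is $g_\infty\in G(\R)^+$ with $g_\infty x=s_0$ and $g_\infty v=\lambda$. Choose $g_j\in\Delta$ converging to $g_\infty$, with $g_jx\in D^\circ$. Then $t(g_jx)\to0$, and (\ref{moved}) gives
$$
 \|r_{\tr}(\eta_{g_j})\|\longrightarrow\infty .
$$
On the other hand, the periods $\gamma g_jx$ converge to $\gamma s_0$, which lies over $\mathcal U$. By (\ref{compare}) and Lemma \ref{bound}, the norms $\|r_{\tr}(\eta_{g_j}^\tau)\|$ are bounded. This contradicts (\ref{invariant}). \qed

\subsection*{Proof of Theorem \ref{rank} for Picard Number $21$}
Here we use the following theorem of Spiess \cite{Sp}. If $A$ is a product of two elliptic curves with good reduction over a $p$-adic field, then the boundary map from $CH^2(A,1)$ to the Picard group of the special fiber is surjective after tensoring with $\Q$.

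The transcendental lattice of $X$ is even and positive definite of rank $2$. By Shioda and Inose \cite{SI}, it is Hodge isometric to the transcendental lattice of a K3 surface $S_1$. Moreover there is a product $A$ of two isogenous CM elliptic curves such that $S_1$ and $A$ both dominate the Kummer surface of $A$. By Witt's theorem the isometry extends to a Hodge isometry $H^2(S_1^{[n]},\Q)\cong H^2(X,\Q)$, which is algebraic in both directions \cite{Mar}. The universal subscheme induces an isomorphism $T^2(S_1)\to T(S_1^{[n]})$. Its transpose, preceded by the $(2n-2)$-th power of an ample class, induces one in the other direction. So there are correspondences $\Phi$ and $\Psi$ inducing isomorphisms
$$
 T^2(A)\xrightarrow{\ \Phi\ }T(X)\xrightarrow{\ \Psi\ }T^2(A).
$$

Put $\Xi=\Psi\Theta\Phi$. If the theorem fails, then $\Xi_*CH^2_{\ind}(A,1)$ is spanned by finitely many cycles $\zeta_i$. Choose a finitely generated ring $\mathcal R\subset\C$ over which the two elliptic curves have smooth models and to which $\Xi$ and the cycles $\zeta_i$ extend. After inverting an integer $N$, the ring $\mathcal R$ is finite over a polynomial ring over $\Z[1/N]$. Let $p\nmid 6N$ be a prime which is inert in the CM field. Send the variables to algebraically independent elements of $\Z_p$, and extend to an isomorphism $\C\cong\overline\Q_p$. This isomorphism takes $\mathcal R$ into $\overline\Z_p$.

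The reduction $A_p$ over $\overline{\mathbb F}_p$ is a product of supersingular elliptic curves, and has Picard number $6$. The Picard number of $A$ is $4$. So
$$
 W=NS(A_p)_\Q/NS(A)_\Q
$$
has dimension $2$, and specialization in \'etale cohomology identifies $W\otimes\Q_2$ with $T^2(A)\otimes\Q_2$. In particular, $\Xi$ acts invertibly on $W$. The boundary map takes decomposable cycles into $NS(A)_\Q$. By the theorem of Spiess it induces a surjection
$$
 \partial:CH^2_{\ind}(A,1)\longrightarrow W ,
$$
which commutes with $\Xi$. But $\partial\zeta_i=0$, because the $\zeta_i$ extend over $\mathcal R$. Hence $\Xi W=0$, a contradiction. \qed

\section{Application to Cubic Fourfolds and Generalized Kummer Type}
The two theorems pass to any variety that shares its transcendental cohomology with a variety of $K3^{[n]}$ type through algebraic correspondences.

\begin{prop}[Transfer]\label{transfer}
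Let $Y$ be a smooth projective variety, and let $X$ be projective of $K3^{[n]}$ type. Suppose that there are algebraic correspondences $\Phi$ and $\Psi$ inducing isomorphisms $T(X)\to T^{2k}(Y)$ and $T^{2k}(Y)\to T(X)$. Then (\ref{HD}) is surjective for $Y$, and $CH^{k+1}_{\ind}(Y,1)$ has infinite rank.
\end{prop}
\begin{proof}
The map $\Phi$ takes the real $(1,1)$-part of $T(X)$ onto the real $(k,k)$-part of $T^{2k}(Y)$. So surjectivity follows from Theorem \ref{surj} and (\ref{funct}). The action of $\Theta=\Psi\Phi$ on $CH^2_{\ind}(X,1)$ factors through $CH^{k+1}_{\ind}(Y,1)$, and its image is infinite dimensional by Theorem \ref{rank}.
\end{proof}

\subsection*{Example: Cubic Fourfolds}
Let $Y\subset\PP^5$ be a smooth cubic. Let $F$ be its variety of lines, with Pl\"ucker class $h$. Beauville and Donagi \cite{BD} proved that $F$ is of $K3^{[2]}$ type, and that the incidence correspondence $\Psi$ induces an isomorphism $H^4(Y,\Q)\to H^2(F,\Q)$. By duality and hard Lefschetz, $\Phi={}^t\Psi\circ h^2$ induces an isomorphism in the other direction. Both maps preserve algebraic classes, so they induce isomorphisms on the transcendental quotients. The cohomology of $Y$ outside degree $4$ is spanned by powers of the hyperplane class. Proposition \ref{transfer} now gives

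\begin{thm}\label{cubic}
For every smooth cubic fourfold $Y$, the map (\ref{HD}) is surjective for all $k$, and $CH^3_{\ind}(Y,1)$ has infinite rank.
\end{thm}

\subsection*{Example: Generalized Kummer Type}
We use a reduction due to Floccari and Varesco \cite{FV}, which rests on two results. Varesco \cite{Va} proved that every Hodge similarity between the rational transcendental lattices of two projective manifolds of generalized Kummer type is algebraic. Floccari \cite{Fl} proved that every projective sixfold of generalized Kummer type has a quotient by a finite symplectic group which is birational to a projective manifold of $K3^{[3]}$ type.

Let $Y$ be projective of generalized Kummer type and of dimension $2n$. Its Beauville-Bogomolov lattice is $U^3\oplus\langle-2n-2\rangle$, where $U$ is the hyperbolic plane. After scaling by $n+1$, this is isometric over $\Q$ to $U^3\oplus\langle-8\rangle$, the lattice for $n=3$. By surjectivity of the period map, there are a sixfold $Y'$ of generalized Kummer type and a Hodge similarity $H^2(Y,\Q)\cong H^2(Y',\Q)$. The sixfold is projective, since it has a rational $(1,1)$-class of positive square. By Varesco's theorem, the isomorphism $T(Y)\cong T(Y')$ and its inverse are algebraic.

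Floccari's theorem gives a generically finite dominant rational map from $Y'$ to a variety $X$ of $K3^{[3]}$ type. Its graph and the transpose of its graph are nonzero on $H^{2,0}$. They therefore induce isomorphisms between the irreducible Hodge structures $T(Y')$ and $T(X)$. Applying Proposition \ref{transfer} once more, we obtain

\begin{thm}\label{kummer}
For every projective manifold $Y$ of generalized Kummer type, the real regulator $CH^2(Y,1)\otimes\R\to H^{1,1}(Y,\R)$ is surjective, and $CH^2_{\ind}(Y,1)$ has infinite rank.
\end{thm}

\begin{rmk}
If the variety in Theorem \ref{surj}, \ref{cubic} or \ref{kummer} is defined over $\overline\Q$, then cycles defined over $\overline\Q$ suffice for surjectivity. Indeed, a complex cycle in $CH^2(X,1)$ is a member of a family of cycles parametrized by a smooth connected variety over $\overline\Q$. By Beilinson's rigidity (see \cite{MS}), $r_{\tr}$ is constant in such a family, so we may take a member over an algebraic point. For a cubic fourfold, we apply this to its variety of lines.
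\end{rmk}

\begin{thebibliography}{99}
\bibitem{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
\bibitem{BD} A. Beauville and R. Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris 301 (1985).
\bibitem{Bei} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem{CM} F. Charles and E. Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces}, Compositio Math. 149 (2013).
\bibitem{CMP} F. Charles, G. Mongardi and G. Pacienza, \emph{Families of rational curves on holomorphic symplectic varieties and applications to $0$-cycles}, Compositio Math. 160 (2024).
\bibitem{CDKL} X. Chen, C. Doran, M. Kerr and J. Lewis, \emph{Normal functions, Picard-Fuchs equations, and elliptic fibrations on K3 surfaces}, J. Reine Angew. Math. 721 (2016).
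\bibitem{CL} X. Chen and J. Lewis, \emph{The Hodge-$\mathcal D$-conjecture for K3 and abelian surfaces}, J. Algebraic Geom. 14 (2005).
\bibitem{Co1} A. Collino, \emph{Griffiths' infinitesimal invariant and higher $K$-theory on hyperelliptic Jacobians}, J. Algebraic Geom. 6 (1997).
\bibitem{Co2} A. Collino, \emph{Indecomposable motivic cohomology classes on quartic surfaces and on cubic fourfolds}, in Algebraic $K$-theory and its Applications (Trieste, 1997), World Scientific, 1999.
\bibitem{Fa} G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Fl} S. Floccari, \emph{Sixfolds of generalized Kummer type and K3 surfaces}, Compositio Math. 160 (2024).
\bibitem{FV} S. Floccari and M. Varesco, \emph{Algebraic cycles on hyper-K\"ahler varieties of generalized Kummer type}, Math. Ann. 391 (2025).
\bibitem{GHSt} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
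\bibitem{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{Moduli spaces of irreducible symplectic manifolds}, Compositio Math. 146 (2010).
\bibitem{Huy} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).
\bibitem{Jan} U. Jannsen, \emph{Deligne homology, Hodge-$\mathcal D$-conjecture, and motives}, in Beilinson's Conjectures on Special Values of $L$-Functions, Academic Press, 1988.
\bibitem{Ma} S. Ma, \emph{Higher Chow cycles, cyclic cubic fourfolds and Lagrangian subvarieties}, preprint.
\bibitem{Mar} E. Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compositio Math. 160 (2024).
\bibitem{MM} S. Mori and S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016, Springer, 1983.
\bibitem{MS} S. M\"uller-Stach, \emph{Constructing indecomposable motivic cohomology classes on algebraic surfaces}, J. Algebraic Geom. 6 (1997).
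\bibitem{Ni} V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
\bibitem{No} M. Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.
\bibitem{Ran} Z. Ran, \emph{Hodge theory and deformations of maps}, Compositio Math. 97 (1995).
\bibitem{SI} T. Shioda and H. Inose, \emph{On singular K3 surfaces}, in Complex Analysis and Algebraic Geometry, Iwanami Shoten, 1977.
\bibitem{Sp} M. Spiess, \emph{On indecomposable elements of $K_1$ of a product of elliptic curves}, $K$-Theory 17 (1999).
\bibitem{Va} M. Varesco, \emph{Hodge similarities, algebraic classes, and Kuga-Satake varieties}, Math. Z. 305 (2023).
\end{thebibliography}

\end{document}
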